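\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
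\newcommand{\cW}{\mathcal{W}}
\newcommand{\op}{\mathrm{op}}

\title{A Whitehead theorem at a single chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At an odd prime, we show that a $v_n$-periodic equivalence between $2$-connected finite complexes is a $K(n)$-equivalence, and that a simply-connected finite complex with no $v_n$-periodic homotopy has none at any lower height.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ravenel \cite{Rav} proved that a finite spectrum with trivial $K(n)$-homology also has trivial $K(n-1)$-homology. This theorem underlies the notion of the type of a finite spectrum. There is also a sharp form of Whitehead's theorem for Morava $K$-theory: a single $K(n)$ detects $p$-local equivalences between simply-connected finite complexes, once $n$ is large compared to their dimension. We prove the corresponding statements for unstable periodic homotopy groups.

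Let $V$ be a finite complex of type $n\geq 1$ with a $v_n$ self-map $v$. The $v_n$-periodic homotopy groups of a pointed space $X$ are obtained from $\pi_*\Map_*(V,X)$ by inverting $v$. They are the homotopy groups of $DV\otimes\Phi_nX$, where $\Phi_n$ is the Bousfield--Kuhn functor \cite{Bou01,Kuh08}. A map $f$ is a \emph{$v_n$-equivalence} if $\Phi_nf$ is an equivalence, and a \emph{$v_0$-equivalence} if it is a rational equivalence. Our starting point is the following result \cite[Theorem 1.4]{BHM}.

\begin{thm}[Barthel--Heuts--Meier]
A map of simply-connected finite complexes which is a $v_n$-equivalence for all $n\geq 0$ is a $p$-local equivalence.
\end{thm}

Its proof needs all the heights $0,\dots,n$ in order to learn something about $K(n)$-homology. For general spaces this cannot be avoided. The space $BU$ has $\Phi_2BU\simeq 0$, although $\Phi_1BU$ and $\widetilde{K(2)}_*BU$ are nonzero; Barkan, Heuts and Shi \cite{BHS} discuss this phenomenon in detail. For finite complexes, Heuts \cite[Question (C1)]{Heu} asked whether $\Phi_nX\simeq0$ implies $\Phi_iX\simeq0$ for $i<n$. We answer this for simply-connected complexes at odd primes.

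\begin{thm}\label{thm:absolute}
Let $p$ be odd, let $n\geq1$, and let $X$ be a simply-connected finite complex with $\Phi_nX\simeq0$. Then $X\to *$ is a $v_i$-equivalence for all $0\leq i\leq n$, and $X$ is $K(n)$-acyclic.
\end{thm}

So a simply-connected finite complex of type $t$ has nonzero $v_n$-periodic homotopy groups at \emph{every} height $n\geq t$. For maps we obtain a Whitehead theorem that uses only one height.

\begin{thm}\label{thm:main}
Let $p$ be odd, let $n\geq1$, and let $f\colon X\to Y$ be a map of simply-connected finite complexes such that $\pi_2f$ has finite cokernel. If $f$ is a $v_n$-equivalence, then $f$ is $(n+1)$-connected and is a $K(i)$-equivalence for all $0\leq i\leq n$. If moreover $X$ and $Y$ have dimension less than $2p^n$, then $f$ is a $p$-local equivalence.
\end{thm}

The Hopf map $S^3\to S^2$ shows that a condition on $\pi_2$ is needed; it can always be met by replacing $Y$ with a principal torus bundle over $Y$. Some bound on the dimension is needed in the last sentence, since highly suspended complexes of type $n+1$ have trivial $\Phi_n$. A $K(n)$-equivalence need not be a $v_n$-equivalence \cite{LS}. Both theorems are deduced from the next one, which is the heart of the paper.

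\begin{thm}\label{thm:descent}
Let $p$ be odd, let $n\geq2$, and let $f$ be a map of simply-connected finite-dimensional complexes. If $\Phi_nf$ is a $K(n)$-equivalence, then $\Phi_{n-1}f$ is a $K(n-1)$-equivalence.
\end{thm}

\begin{rem}
Two things are not proved here. We do not treat $p=2$, because Section \ref{sec:EM} uses that Morava $K$-homology is symmetric monoidal. And for maps, as opposed to spaces, we show that $\Phi_if$ is a $K(i)$-equivalence for $i<n$, but not that it is an equivalence. The two conditions agree for $i=1$.
\end{rem}

Here is the idea. Suppose that $\Phi_nX\simeq0$. Then every $v_{n-1}$-periodic class of $X$ can be spread out over $BC_p$, after a localization that $K(n)$ does not see. By Miller's theorem \cite{Mil} a finite complex receives no essential maps from $BC_p$. We prove a version of this which survives the localization, but which only gives information about the suspension spectra of powers of $\Omega X$. To exploit it we show that these suspension spectra determine $K(n-1)_*\Phi_{n-1}X$, for every simply-connected space $X$ (Theorem \ref{thm:detect}). This last result is modelled on the comparison between $\Phi_n$ and topological Andr\'e--Quillen cohomology due to Behrens and Rezk \cite{BR}. That comparison fails for general finite complexes \cite{BH}, which is why we must pass to the loop space.

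Section \ref{sec:periodic} collects consequences of Bousfield's work. Section \ref{sec:EM} measures the failure of convergence of the Eilenberg--Moore spectral sequence of a loop space, and Section \ref{sec:detect} applies this to periodic homotopy. Section \ref{sec:sullivan} contains the version of Miller's theorem. The three theorems above are proved in Section \ref{sec:proof}.

\subsection*{Conventions}
The prime $p$ is odd. Spaces are pointed, and spectra and simply-connected spaces are $p$-local. A finite complex is the $p$-localization of a finite CW-complex. Acyclicity refers to reduced homology, and $X\langle d\rangle$ is the $d$-connected cover. We work with $\infty$-categories, enlarging the universe when we form presheaves or pro-objects.

\section{Periodic homotopy and Morava $K$-homology}\label{sec:periodic}

We use the following facts from \cite{Bou94,Bou01,Kuh08}. The functor $\Phi_n$ preserves finite limits, is insensitive to connected covers, and satisfies $\Phi_n\Omega^\infty\simeq L_{T(n)}$. For $V$ of type $n$ with a $v_n$ self-map $v$, the functor $\Phi_V=DV\otimes\Phi_n$ preserves filtered colimits. The space $\Omega^\infty\Phi_VX$ is the telescope of $v$ acting on $\Map_*(V,X)$, and the map $\Map_*(V,X)\to\Omega^\infty\Phi_VX$ is a $v_n$-equivalence.

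Let $P_n$ be nullification with respect to an $(n+2)$-connected suspension of type $n$. The map $X\to P_nX$ has $(n+2)$-connected fiber and is a $v_i$-equivalence for $i<n$, while $\Phi_nP_nX\simeq0$. If $n\geq2$ and $V$ has type $n-1$ and is sufficiently suspended, then $\Map_*(V,Z)\simeq\Omega^\infty\Phi_VZ$ for all $P_n$-local spaces $Z$. Hence $\Phi_{n-1}$ preserves limits of $P_n$-local spaces.

The next lemma is in the spirit of \cite{Bou97,Bou01}. The first step of its proof follows the analysis of units in \cite{AHR}.

\begin{lem}\label{lem:acyclic}
Suppose that $K(i)_*\Phi_iX=0$ for $1\leq i\leq n$. Then $X\langle n+1\rangle$ is $K(n)$-acyclic, and so is $X\langle n\rangle$ if $\pi_{n+1}X$ is torsion.
\end{lem}

\begin{proof}
By \cite{RW}, $K(\pi,j)$ is $K(n)$-acyclic for $j\geq n+2$, and for $j=n+1$ if $\pi$ is torsion. Call $X$ \emph{negligible} if $(\Omega^kX)\langle n+1\rangle$ is $K(n)$-acyclic for all $k\geq0$. This property is insensitive to connected covers, and it is preserved by looping, delooping, extensions and filtered colimits. We must show that $X$ is negligible.

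First, $\Omega^\infty M$ is negligible for any spectrum $M$ with $L_nM\simeq0$. Put $Y=\Omega^\infty\tau_{>n+1}M$ and $A=L_{K(n)}\Sigma^\infty_+Y$, and let $g$ be the connected cover of $gl_1A$. Applying $\Phi_i$ shows that $g$ and $A$ have the same $T(i)$-localizations for $i\geq1$. So $L_n^fg$ is $L_n$-local, and the tautological map $\tau_{>n+1}M\to g$ lifts to the fiber of $g\to L_n^fg$. This fiber is a filtered colimit of spectra $DW\otimes g$ with $W$ finite of type $>n$. Each of these is bounded above, since $\Omega^\infty g$ is a component of $\Omega^\infty A$. Thus $Y\to\Omega^\infty A$ factors through a $K(n)$-acyclic space, so it is constant and $Y$ is $K(n)$-acyclic. The same applies to the shifts of $M$.

Next we show by downward induction on $i\leq n+1$ that $\Map_*(W,X)$ is negligible for all finite $W$ of type at least $i$. For $i=n+1$ its highly connected covers have no $v_j$-periodic homotopy for $j\leq n$, and \cite[Proposition 3.4]{BHM} applies. Let $W$ have type $i$ with $1\leq i\leq n$. After suspending it has a self-map $v$, and there is a fiber sequence
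\[
\operatorname{colim}_j\Map_*(W/v^j,X)\to\Map_*(W,X)\to\Omega^\infty\Phi_WX.
\]
The fiber is negligible by induction, and the base because $L_n\Phi_WX\simeq0$. For $i=0$ use $v=p$; the base is then rational. Taking $W=S^2$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:null}
If $F$ is connected and $K(n)_*\Phi_nF=0$, then $\Omega F\to\Omega P_nF$ is a $K(n)$-equivalence.
\end{cor}

\begin{proof}
The fiber of this map is $(n+1)$-connected and satisfies the hypothesis of Lemma \ref{lem:acyclic}.
\end{proof}

A map $f$ of connected spaces is a \emph{parametric} $E$-equivalence if $\Omega f$ is an $E$-equivalence. Equivalently, $f$ induces an equivalence on local systems of $E$-local spectra \cite[\S2.1]{BHS}. Hence these maps are stable under finite products and pushouts.

\section{The Eilenberg--Moore spectral sequence of a loop space}\label{sec:EM}

Fix $m\geq1$. Let $E$ be a Morava $E$-theory of height $m$ with finite residue field $k$. Let $K=E/(p,u_1,\dots,u_{m-1})$, with its homotopy commutative multiplication. Then $|M|=\pi_*(K\otimes_EM)$ defines a symmetric monoidal homological functor from $E$-modules to super vector spaces over $k$. We extend it to pro-objects. For pro-vector spaces, tensor products and cofiltered limits are exact and commute with each other, and constant objects are injective. Arguments with elements are to be read in this abelian category.

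Let $\cP\subset\Pro(\mathrm{Mod}_E)$ consist of the modules over the idempotent pro-algebra of Koszul quotients $\{E/(p^j,u_1^j,\dots,u_{m-1}^j)\}_j$. The functor $|-|$ is conservative on $\cP$, and the tensor product preserves limits. Let $\cC$ be the $\infty$-category of cocommutative coalgebras in $\cP$. Its finite products are tensor products, its colimits and totalizations are computed in $\cP$, and its pullbacks are cobar constructions. A space $Y$ gives an object $E[Y]$ of $\cC$, the image of $E\otimes\Sigma^\infty_+Y$.

Let $G$ be a connected loop space. The map $E[\Omega G]\to\Omega E[G]$ is a map of $\mathbb{E}_2$-groups in $\cC$. It need not be an equivalence, but its fiber is acyclic in the following sense.

\begin{prop}\label{prop:EM}
Let $Z$ be the fiber of $E[\Omega G]\to\Omega E[G]$ in $\cC$. Then $\Tor^{|Z|}_t(k,k)=0$ for all $t>0$.
\end{prop}

We need some algebra first. Write $\Sym$ and $\Gamma$ for free supercommutative and divided power algebras, and $\bigwedge$ for $\Sym$ on odd generators. Let $A$ be a commutative and cocommutative Hopf superalgebra over $k$, with augmentation ideal $I$. Let $A^{[j]}$ be the Hopf subalgebra of $p^j$-th powers of even elements, and put $B_j=k\otimes_{A^{[j]}}A$. The following facts are standard \cite{DG,Mas,Tat}.
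\begin{itemize}
\item[(1)] $A$ is a filtered union of local complete intersections. Naturally, $\Tor^A(k,k)=\Gamma(I/I^2\oplus V(A))$, with $I/I^2$ in degree $1$ and $V(A)$ even and in degree $2$.
\item[(2)] $A$ is flat over $A^{[j]}$, and it is an injective $B_j$-comodule with coinvariants $A^{[j]}$. The sequence $0\to V(A^{[j]})\to V(A)\to V(B_j)$ is exact.
\item[(3)] As an algebra, $B_j$ is a tensor product of exterior algebras and algebras $k[x]/x^{p^a}$ with $a\leq j$.
\end{itemize}
Consider the pro-Hopf algebras $\widehat A=\{A/I^d\}_d$ and $N=\{A^{[j]}\}_j$.

\begin{lem}\label{lem:cotor}
$\Cotor_{\widehat A}(A,k)$ is $N$, concentrated in degree zero.
\end{lem}

\begin{proof}
Since $\widehat A=\lim_j\widehat B_j$, it suffices to show that $\Cotor_{\widehat B_j}(A,k)=A^{[j]}$. By (2) this reduces to $\Cotor_{\widehat B_j}(B_j,k)=k$. The cobar complex in question is the acyclic complex $B_j^{\otimes(\bullet+1)}$, completed along the diagonal ideal. Filter it by powers of that ideal. For one of the monogenic factors in (3) the complex is graded, and degree and filtration differ by less than $p^j$. So its spectral sequence is reduced to $k$ on the page $p^j$. By the K\"unneth theorem the same holds for $B_j$, which proves the claim.
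\end{proof}

\begin{lem}\label{lem:SS}
Let $(E_r)_{r\geq2}$ be a spectral sequence of graded connected bicommutative Hopf superalgebras, either discrete or degreewise profinite, with $d_r$ odd and of degree $r$. Suppose that $E_2=\Sym(P_1\oplus P_2)\otimes\bigwedge Y$ is primitively generated, with $P_e$ even of degree $e$ and $Y$ odd of degree $1$. Let $Y_r\subset Y$ be the subspace surviving to $E_r$. Then
\[
E_r=\Sym(P_1\oplus P_2)/(d_iY_i:i<r)\otimes\textstyle\bigwedge Y_r.
\]
Moreover $d_r=0$ unless $r+1=ep^a$ with $e\in\{1,2\}$. In that case $d_r$ maps $Y_r/Y_{r+1}$ isomorphically onto the $p^a$-th powers of a subspace $P^{(r)}\subset P_e$, and the subspaces $P^{(r)}$ are independent.
\end{lem}

\begin{proof}
Assume this for the earlier pages. The primitives of $E_r$ are then $Y_r$ and the $p$-power powers of $P_1$ and $P_2$. Since $d_r$ preserves primitives and raises degrees, it kills $P_1$ and $P_2$. It sends $Y_r$ to the primitives of degree $r+1$. These are zero unless $r+1=ep^a$, and then they are the $p^a$-th powers of a complement in $P_e$ to the earlier subspaces $P^{(i)}$. So $E_r$ is the tensor product of the Koszul complex of a regular sequence and an algebra with zero differential.
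\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:EM}]
Put $R=E[\Omega G]$, $A=|R|$ and $U=|E[G]|$, and let $\overline U$ be the reduced part of $U$. Let $J_s$ be the $s$-th tensor power over $R$ of the augmentation ideal of $R$. As $E[G]=E\otimes_RE$, the cobar construction $\widehat R=\Omega E[G]$ is the pro-object $\{R/J_s\}$. The filtration $J_s$ gives the Eilenberg--Moore spectral sequence, which is a spectral sequence of Hopf algebras with $E_2=\Cotor_U(k,k)$. There is an exact sequence
\[
|J_2|\xrightarrow{\ \mu\ }I\xrightarrow{\ \sigma\ }\overline U\xrightarrow{\ \partial\ }|J_2|,
\]
in which $\sigma$ is the homology suspension, and there is a product $\pi\colon I\otimes_AI\to|J_2|$.

The spectrum $\Sigma^2J_2$ is the quotient of the bar construction $E[G]$ by its $1$-skeleton. Therefore, if $u\in\overline U$ has bar filtration $2$ and is represented by a cycle $\xi\in I\otimes_AI$, then $\partial u=\pi(\xi)$. The map $|J_2|\to|J_2/J_3|=\overline U\otimes\overline U$ is induced by the reduced diagonal of $G$.

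\emph{Step 1: the $E_2$-page.} By (1), the dual of the bar spectral sequence $\Tor^A(k,k)\Rightarrow U$ satisfies the hypotheses of Lemma \ref{lem:SS}. Its odd generators are dual to the even part of $I/I^2$. So the dual of $\gr U$ is the tensor product of an exterior algebra, a polynomial algebra, and truncated polynomial algebras on the spaces $P^{(r)}$. Here $P^{(r)}$ is dual to the image of the bar differential $d^r$ in filtration $1$. It follows that the kernel of $\sigma$ on $I/I^2$ is even and that the primitives of $\gr U$ are $\sigma I\oplus V(A)$. Furthermore, $\Cotor_{\gr U}(k,k)$ is freely generated by these primitives and by the classes in $\Cotor^2$ dual to the truncation relations.

All these generators lift to cocycles for $U$. The primitives do so because they have filtration at most $2$. For the others, let $\gamma\in E^r_{r+1}$. It is represented by an element of $|J_2|$ whose image $w\in I$ represents $d^r\gamma$. The image of that element in $\overline U\otimes\overline U$ is a cocycle whose leading term is the reduced coproduct of $\gamma$. If $d_ry=z^{p^a}$ in the dual spectral sequence, then this term takes the value $\langle\gamma,z^{p^a}\rangle=\pm\langle w,y\rangle$ on $z^{p^a-1}\otimes z$. Letting $w$ run through a basis of the image of $d^r$ therefore gives the required generators.

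We have obtained the following data. There is a complement $W=W_1\oplus W_2$ of $I^2$ in $I$, where $\sigma$ is injective on $W_1$, and $W_2$ is even and comes with a lift to $|J_2|$. There is a space $Y\cong V(A)$ of even primitives of $U$ of bar filtration $2$, on which $\partial$ is injective. With $S=\Sym(W)$ we have
\[
E_2=S\otimes\textstyle\bigwedge Y,
\]
where $W_e$ has degree $e$ and $Y$ is odd of degree $1$. The reduced coproduct of a class in $W_2$ lies in $W_1\otimes W_1$. After correcting by products we may thus assume that $W_2$ is primitive in $E_2$. Now Lemma \ref{lem:SS} applies, and $S$ consists of permanent cycles. Let $Y_r\subset Y$ be the subspace surviving to $E_r$, and let $T$ be the pro-vector space $\{Y_r\}_r$.

\emph{Step 2: differentials are relations in $A$.} For $a,b\in I$ we have $\pi(a\otimes b\mp b\otimes a)=\pm\partial(\sigma a\cdot\sigma b)$, which vanishes if $\sigma b=0$. Hence
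\[
\varphi(w_1\cdots w_l)=\pi(w_1\otimes w_2\cdots w_l)
\]
is a well-defined $S$-linear map from the part of $S$ of degree at least $3$ to $|J_2|$. If $\rho\in S$ has degree $s$, then $\varphi(\rho)$ lifts to an element of $|J_s|$ detected by $\rho$. We claim:

\smallskip\noindent
$(*)$ For $y\in Y_r$ and $d>r+1$ there is $\rho\in S$, with all terms of degree at least $r+1$, such that $\partial y\equiv\varphi(\rho)$ modulo $\pi(I\otimes I^d)$.
\smallskip

Note that the part of $\rho$ of degree $r+1$ then represents $d_ry$. Also $\rho$ maps into $I^d\subset A$, because $\mu\partial=0$.

For $r=2$, write $\partial y=\pi(\xi)$ and approximate $\xi$ by an element of $S^+\otimes S^+$. Its component in $W_1\otimes W_1$ vanishes because $y$ is primitive, and this proves $(*)$. Suppose that $y\in Y_{r+1}$, and take $\rho$ as given by $(*)$ for $r$. By Lemma \ref{lem:SS} and induction, the part of $\rho$ of degree $r+1$ agrees with that of a sum $\sum s_i\rho_i$. Here $s_i\in S^+$, and $\rho_i$ belongs to some $y_i\in Y_{r_i}$ with $r_i<r$. As $I$ annihilates the image of $\partial$, we have $\varphi(s_i\rho_i)\equiv s_i\,\partial y_i=0$. Subtracting this sum from $\rho$ proves $(*)$ for $r+1$.

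Now let $a\in I$ come from $|J_s|$, and write $a\equiv\rho$ modulo $I^s$ with $\rho\in S$. If the lowest term of $\rho$ has degree less than $s$, it is a boundary. By $(*)$ we can remove it without changing $\rho$ modulo $I^s$. Repeating this gives $a\in I^{\lceil s/2\rceil}$. So the images of the $|J_s|$ define the $I$-adic topology on $A$, and $\widehat A$ is a subobject of $|\widehat R|$. Lemma \ref{lem:SS} gives $\gr|\widehat R|=\gr\widehat A\otimes\bigwedge T$.

The odd part of $\Cotor^2$ of this graded Hopf algebra is spanned by products of an even and an odd primitive. A symmetric odd $2$-cocycle is therefore a coboundary. Hence $T$ lifts to primitives of $|\widehat R|$, and
\[
|\widehat R|\cong\widehat A\otimes\textstyle\widehat{\bigwedge}T
\]
as pro-Hopf algebras.

\emph{Step 3: the fiber.} We have $Z=\Tot(R\otimes\widehat R^{\otimes\bullet})$. By Lemma \ref{lem:cotor} the resulting multiplicative spectral sequence has
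\[
E_2=\Cotor_{|\widehat R|}(A,k)=N\otimes\Sym(T),
\]
where $T$ now lies in filtration $1$ and even total degree. Everything is even, so the spectral sequence collapses. Thus $|Z|$ has a complete multiplicative filtration with associated graded $N\otimes\Sym(T)$.

Filter the bar complex of $|Z|$ accordingly. The pro-algebra $N$ has no indecomposables, so by (1) the first page is the cofree cocommutative coalgebra
\[
\Gamma(V(N))\otimes\textstyle\bigwedge T,\qquad V(N)=\{V(A^{[j]})\}_j.
\]
The first differential is a coderivation. For degree reasons it is determined by its component $d\colon V(N)\to T$. If $d$ is an isomorphism, the first page is an acyclic Koszul complex and the proposition follows.

To compute $d$, represent a class by a cycle $\xi\in N^+\otimes N^+$, lift it to $|Z|^+\otimes|Z|^+$, and multiply. The product $z$ has filtration $1$, and $d\xi$ is its image under $\epsilon\otimes1\colon N\otimes T\to T$. The nullhomotopy of $Z\to R\to\widehat R$ gives a $Z$-linear map $\kappa$ from the augmentation ideal of $Z$ to $\fib(R\to\widehat R)$, and from there to $J_2$. By linearity, $\kappa(z)=\pi(\xi)$. On the other hand $\kappa$ factors through $\Tot_1$, and on $N\otimes T$ it is the connecting map $\epsilon\otimes\partial$. Hence $\partial(d\xi)=\pi(\xi)$. This says that $d$, followed by the inclusion $T\subset Y\cong V(A)$, is the natural map $V(N)\to V(A)$. So $d$ is injective by (2).

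Finally let $y\in Y_r$ with $r\geq2p^j+2$. By $(*)$ we have $\partial y=\pi(\xi)$ with $\xi\in I\otimes I^{p^j}$. Then $\xi$ is a cycle representing $y\in V(A)$. By (3), $\Tor_2^{B_j}(k,k)$ lies in polynomial degrees at most $p^j$, so $y$ maps to zero in $V(B_j)$. By (2) it lies in $V(A^{[j]})$. Thus $d$ is surjective.
\end{proof}

\section{Periodic homotopy and the homology of the loop space}\label{sec:detect}

We keep the height $m$ and write $L=L_m^f$. Choose $V$ of type $m$ with a $v_m$ self-map, and put
\[
\Phi=DV\otimes\Phi_V=DV\otimes DV\otimes\Phi_m.
\]
Let $\mathbb F$ be the opposite of the category of finite pointed sets. A pointed space $G$ gives a functor $S\mapsto G^S=\Map_*(S,G)$ on $\mathbb F$. We write $\{\lambda,M\}$ for the limit of a diagram $M$ weighted by a diagram of spectra $\lambda$.

\begin{defn}
A functor $q$ from pointed spaces to spectra is \emph{loop-finite} if $q(X)=\{\lambda,\Sigma^\infty_+(\Omega X)^\bullet\}$ for a finite object $\lambda$ of $\Fun(\mathbb F,\Sp)$.
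\end{defn}

A finite weighted limit of spectra is also a finite weighted colimit, and a finite weight desuspends to pointed spaces after suspending it often enough. So for large $N$ the spectrum $\Sigma^Nq(X)$ is a suspension spectrum, naturally in $X$.

\begin{thm}\label{thm:detect}
There is a cofiltered system of loop-finite functors $q_\alpha$, with compatible natural maps $\Phi\to Lq_\alpha$, such that
\[
K(m)_*\Phi(X)\longrightarrow\{K(m)_*q_\alpha(X)\}_\alpha
\]
is an isomorphism of pro-groups for every simply-connected space $X$.
\end{thm}

We begin with a form of Pirashvili's vanishing lemma.

\begin{lem}\label{lem:additive}
Let $\mathcal A$ be a small pointed $\infty$-category with finite products, and let $\lambda\colon\mathcal A\to\Sp$ preserve them. Let $M$ and $M'$ be functors from $\mathcal A$ to a complete stable symmetric monoidal $\infty$-category which send $0$ to the unit. Then $\{\lambda,M\otimes M'\}\simeq\{\lambda,M\}\oplus\{\lambda,M'\}$.
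\end{lem}

\begin{proof}
The product $\Pi\colon\mathcal A^2\to\mathcal A$ is right adjoint to the diagonal, so the left side is $\{\lambda\Pi,M\boxtimes M'\}$. Now $\lambda\Pi=\lambda\,\mathrm{pr}_1\oplus\lambda\,\mathrm{pr}_2$, and $\mathrm{pr}_i$ is right adjoint to the inclusion of the $i$-th axis.
\end{proof}

Let $\ell\colon\mathbb F\to\Sp$ send $S$ to the Spanier--Whitehead dual of $\Sigma^\infty S$. The \emph{primitives} of a pointed object $C$ of $\cC$ are
\[
\Prim(C)=\{\ell,C^\bullet\}\in\cP.
\]
This functor preserves finite products by Lemma \ref{lem:additive}. It preserves totalizations because tensor powers do, and hence it preserves fibers. The same definition and properties apply to coalgebras of pro-objects in any stable symmetric monoidal $\infty$-category.

\begin{prop}\label{prop:loop}
For a connected loop space $G$, the map $\Prim(E[\Omega G])\to\Sigma^{-1}\Prim(E[G])$ is an equivalence in $\cP$.
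\end{prop}

\begin{proof}
The fiber of this map is $\Prim(Z)$, with $Z$ as in Proposition \ref{prop:EM}. We show that it vanishes by the method of Bousfield's key lemma \cite{Bou94,Bou97}.

For $C\in\cC$ the augmented simplicial object $Z^{\otimes\bullet}\otimes C\to C$ given by the bar construction is a colimit diagram. Indeed, this can be checked by tensoring with $K$ and mapping into constant $K$-modules. The resulting spectral sequence collapses by Proposition \ref{prop:EM}.

Let $Q$ be the classifying object of $Z$ in presheaves on $\cC$. It is a connected group object, and the previous paragraph says that the internal mapping object $\Map_*(Q,\Omega Q)$ is contractible. So the group object $\Map_*(Q,Q)$ is $0$-truncated. Consequently $\Map_*(Q'\wedge Q,Q)$ is contractible for every connected pointed presheaf $Q'$. It follows inductively that $\Map_*(Q^r,Q)\simeq\Map_*(Q,Q)^r$. The powers of $Q$ therefore span an ordinary additive category.

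The functor $Q^r\mapsto K\otimes_E\Prim(\Omega Q^r)$ on this category preserves products. Hence the endomorphism ring spectrum of $K\otimes_E\Prim(Z)$ receives a ring map from $H\Z$, and so it is $K(m)$-acyclic. It is also a $K$-module. Thus it is zero, and $\Prim(Z)\simeq0$.
\end{proof}

Let $\cF$ be the $\infty$-category of functors from pointed spaces to $L\Sp$ that preserve filtered colimits, with the pointwise tensor product. For finite $A$ it contains the compact object $h_A=L\Sigma^\infty_+\Map_*(A,-)$, which is a pointed cocommutative coalgebra.

\begin{prop}\label{prop:double}
There are a spectrum $c$ and an equivalence $\Phi\simeq\Prim(h_{S^2})^c$ in $\Pro(\cF)$.
\end{prop}

\begin{proof}
Apply $\Phi_m$ to the maps $\Map_*(V,X)\to Q\Map_*(V,X)\to\Omega^\infty\Phi_VX$. This exhibits $\Phi$ as a retract of $DV\otimes h_V$, so $\Phi$ is compact in $\cF$. By \cite[\S4]{EHMM} it preserves geometric realizations of highly connected spaces.

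In fact it preserves realizations of simply-connected spaces $X_\bullet$. For $j\geq2$ the levelwise fiber sequences $X_\bullet\langle j\rangle\to X_\bullet\langle j-1\rangle\to K(\pi_jX_\bullet,j)$ have connected bases, so they realize to a fiber sequence. Its base is a product of Eilenberg--Mac Lane spaces, on which $\Phi$ vanishes. So we may pass to covers.

Let $\cW$ be the $\infty$-category of finite wedges of $2$-spheres. It generates simply-connected spaces freely under sifted colimits, so $\Phi$ is left Kan extended from $\cW$. Being compact, $\Phi$ lies in the thick subcategory generated by the $h_A$ with $A\in\cW$. Put $w(A)=\Nat(\Phi,h_A)$, a functor $\cW^\op\to\Sp$. The evaluation map $\Phi\to\{w,h_\bullet\}$ is an equivalence in $\Pro(\cF)$, because the analogous map is one for each generator $h_A$.

Since $h_{A\vee A'}=h_A\otimes h_{A'}$ and $\Phi$ preserves products, Lemma \ref{lem:additive} shows that $w$ preserves products. Consider $i=\Sigma^2\colon\mathbb F\to\cW^\op$. Product-preserving functors to $\Sp$ on $\mathbb F$ are pointed objects of $\Sp$, and those on $\cW^\op$ are $\mathbb E_2$-groups in $\Sp$. Both are just spectra, so $i^*$ is an equivalence between these two $\infty$-categories. Its left adjoint is the left Kan extension $i_!$, which preserves the property of preserving products. Hence $w\simeq i_!(\ell\otimes c)$ with $c=w(S^2)$, and
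\[
\Phi\simeq\{\ell\otimes c,h_{\Sigma^2\bullet}\}=\Prim(h_{S^2})^c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}]
The map of coalgebras $h_{S^2}\to\Omega h_{S^1}$ gives a map
\[
\Phi\simeq\Prim(h_{S^2})^c\longrightarrow\Sigma^{-1}\Prim(h_{S^1})^c=\{\Sigma\ell\otimes c,h_{\Sigma\bullet}\}
\]
in $\Pro(\cF)$. Writing $\Sigma\ell\otimes c$ as a filtered colimit of finite weights identifies the target with a system $\{Lq_\alpha\}$ of the required form. Evaluating at $X$ and tensoring with $E$ is a symmetric monoidal functor $\Pro(\cF)\to\cP$ that preserves limits. It takes the displayed map to an equivalence, by Proposition \ref{prop:loop} for $G=\Omega X$.
\end{proof}

\section{A chromatic Sullivan conjecture}\label{sec:sullivan}

Put $n=m+1$ and $B=BC_p$. For a spectrum $M$ we write $M^B$ for the reduced cotensor, and we define
\[
\cT(M)=L\big((L_{K(n)}M^{\otimes p})^{tC_p}\big).
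\]
This is an exact functor which inverts $K(n)$-equivalences. The Tate diagonal \cite{NS} gives a natural map $\delta\colon M\to\cT(M)$, which on suspension spectra is induced by the diagonal of the space.

The next lemma strengthens Bousfield's theorem that $K(n)$-acyclic spaces are $K(m)$-acyclic \cite{Bou99}. Like that theorem, it rests on the unstable splittings of Boardman and Wilson.

\begin{lem}\label{lem:injective}
If $M$ is a shift of a suspension spectrum, then $K(m)_*\delta$ is injective.
\end{lem}

\begin{proof}
Let $z$ be a nonzero element of the kernel. Write $K(m)$ as a filtered colimit of finite spectra $D$. For suitable $D$, the class $z$ comes from a homotopy class $x$ of $M'=D\otimes M$ with $\delta x=0$. The spectrum $M'$ is again a shift of a suspension spectrum, and there is a class $y\in K(m)^*M'$ with $y(x)=1$.

For a space $Y$ and $r\leq0$ we have $K(m)^r(Y)=k(m)^r(Y)$, and $P(m)^r(Y)\to k(m)^r(Y)$ is surjective by \cite{BW}. So a multiple of $y$ by a power of $v_m$ lifts to $P(m)^*M'$. Every nonzero element of $P(m)_*$ is taken to a power of $v_m$ by a stable operation \cite{JW}. We therefore get a map from $M'$ to a shift of $MU/I_m$ that sends $x$ to some $v_m^N$, where $I_m=(p,\dots,v_{m-1})$. By naturality $\delta(v_m^N)=0$ in $\cT(MU/I_m)$.

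Now $R=L((L_{K(n)}MU)^{tC_p})$ is an $MU$-algebra via the Tate diagonal. Replacing tensor powers over the sphere by tensor powers over $MU$ gives a map $\cT(MU/I_m)\to R\otimes_{MU}MU/I_m$ under $MU/I_m$. Hence $v_m$ is nilpotent in the ring $R\otimes_{MU}MU/I_m$, and $R$ is $K(m)$-acyclic. This is absurd: $R$ has a ring map to $L(E_n^{tC_p})$, which is not $K(m)$-acyclic \cite{HS}.
\end{proof}

Call a simply-connected space \emph{admissible} if it receives a parametric $K(n)$-equivalence from a simply-connected finite-dimensional complex.

\begin{prop}\label{prop:sullivan}
Let $q$ be loop-finite and let $\Phi\to Lq$ be a natural map. Then the composite
\[
\Phi(\Map_*(B,X))\longrightarrow\Phi(X)^B\longrightarrow(Lq(X))^B\xrightarrow{\ \delta\ }\cT(q(X))^B
\]
is null as a natural transformation on admissible spaces $X$.
\end{prop}

\begin{proof}
Let $\Gamma=H\times C$, where $H$ and $C$ are two copies of $C_p$, and let $\chi\colon\Gamma\to C_p$ be the sum. Give $X$ the trivial action, and consider the pointed $\Gamma$-spaces
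\[
X_1=\Map(\Gamma/C,X),\qquad X_2=\Map(\Gamma/\ker\chi,X),\qquad X_3=X_1\cup_XX_2,
\]
where the pushout is taken along the diagonals. Pullback along $\chi$ is a map $\Map_*(B,X)\to X^{h\Gamma}$. Its composite to $X_1^{h\Gamma}=X^{hC}$ is the standard inclusion of pointed maps into free maps. Its composite to $X_2^{h\Gamma}=X^{h\ker\chi}$ is null. Hence
\[
\Map_*(B,X)\longrightarrow X_1^{h\Gamma}\longrightarrow X_3^{h\Gamma}
\]
is null, naturally in $X$.

For a pointed $\Gamma$-space $P$, let $t(P)=L((L_{K(n)}q(P))^{tH})$, a spectrum with $C$-action. There are natural $C$-equivariant maps $\Phi(P^{hH})\to Lq(P^{hH})\to t(P)$, and these give a map $\Phi(P^{h\Gamma})\to t(P)^{hC}$. The group $C$ acts trivially on $X_1$. Since $\cT$ is exact and $q$ is loop-finite, $t(X_1)=\cT(q(X))$. The map $\Phi(X)=\Phi(X_1^{hH})\to t(X_1)$ is the one given by $\delta$. It therefore suffices to prove that $t(X_1)\to t(X_3)$ is an equivalence.

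This statement involves only the action of $H$, for which $X_1$ and $X_2$ are both $X^p$ with the cyclic action. It is invariant under parametric $K(n)$-equivalences of $X$, so we may assume that $X$ is finite-dimensional. Call an $H$-spectrum \emph{nilpotent} if it lies in the thick subcategory generated by induced spectra. Nilpotent spectra form a tensor ideal on which $(L_{K(n)}-)^{tH}$ vanishes.

Let $F$ be the fiber of the diagonal $X\to X^p$. Then $\Sigma F$ is the quotient of the path space of $X^p$ by the part lying over $X$. The pair $(X^p,X)$ has free $H$-cells, in finitely many dimensions. So $\Sigma^\infty\Sigma F$ has a finite filtration with induced quotients, and it is nilpotent. The natural equivalence $\Sigma\Omega\Sigma F\simeq\Sigma F\wedge(\Omega\Sigma F)_+$ shows that $\Sigma^\infty\Omega\Sigma F$ is nilpotent too.

The fold map $X_3\to X_1$ is an $H$-equivariant retraction with fiber $\Sigma F$. Thus $\Omega X_3\simeq\Omega X_1\times\Omega\Sigma F$ as $H$-spaces. It follows that $\Sigma^\infty_+(\Omega X_1)^S\to\Sigma^\infty_+(\Omega X_3)^S$ has nilpotent cofiber for every finite pointed set $S$. The same is then true of $q(X_1)\to q(X_3)$.
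\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Let $F$ be the fiber of $f\colon X\to Y$, so that $K(n)_*\Phi_nF=0$, and put $m=n-1$. Let $q$ be one of the functors of Theorem \ref{thm:detect}, and let $q(f)$ be the fiber of $q(X)\to q(Y)$. That theorem, applied to $X$ and $Y$, shows that every nonzero element of $K(m)_*\Phi(F)$ has nonzero image in some $K(m)_*q(f)$. The spectrum $q(f)$ is a shift of a suspension spectrum. By Lemma \ref{lem:injective} it is thus enough to prove that
\[
\psi\colon\Phi(F)\longrightarrow Lq(f)\xrightarrow{\ \delta\ }\cT(q(f))
\]
is zero on $K(m)$-homology.

Put $F'=P_nF$ and $X'=X\cup_FF'$. By Corollary \ref{cor:null} the map $X\to X'$ is a parametric $K(n)$-equivalence, so $X'$ is admissible. The nullhomotopy of $F\to Y$ extends $f$ to a map $f'\colon X'\to Y$, and it extends $F\to\fib(f')$ over $F'$. We have $\Phi(F)\simeq\Phi(F')$ and $\cT(q(f))\simeq\cT(q(f'))$. Under these equivalences $\psi$ is the composite
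\[
\Phi(F')\to\Phi(\fib(f'))\to\cT(q(f')).
\]
Apply Proposition \ref{prop:sullivan} to $f'$ and pass to fibers. We find that
\[
\Phi(\Map_*(B,F'))\longrightarrow\Phi(F')^B\xrightarrow{\ \psi^B\ }\cT(q(f'))^B
\]
is null. The first map is an equivalence, since $F'$ is $P_n$-local. So $\psi^B$ is null.

The suspension spectrum of $B$ is $T(m)$-locally dualizable, by Kuhn's Tate vanishing theorem \cite{Kuh04}. After $T(m)$-localizing the target of $\psi$, the map induced by $\psi^B$ on $K(m)$-homology is therefore $K(m)_*\psi\otimes\widetilde{K(m)}{}^*B$. As $\widetilde{K(m)}{}^*B\neq0$, we conclude that $K(m)_*\psi=0$.
\end{proof}

The remaining argument climbs the Postnikov tower of the fiber, as in \cite{BHM}. We can no longer use integral Morava $K$-theory, because we do not know in advance that $f$ is a rational equivalence.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be the fiber of $f$. It is a simple space with finitely generated homotopy groups and finite fundamental group. By Theorem \ref{thm:descent} we have $K(i)_*\Phi_iF=0$ for $1\leq i\leq n$. So Lemma \ref{lem:acyclic} applies to $F$ at each of these heights.

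We first show that $\pi_2F$ is finite. The map $F\to\tau_{\leq2}F$ is a $K(1)$-equivalence. If $\pi_2F$ were infinite, there would be maps $K(\Z_{(p)},2)\to\tau_{\leq2}F\to K(\Z_{(p)},2)$ with essential composite. Then $\widetilde{K(1)}{}^*F$ would contain an even class $x$ that is not nilpotent. The spectral sequence $H^*(Y;K(1)^*F)\Rightarrow K(1)^*X$ is multiplicative and has only finitely many nonzero pages of differentials. Hence some $x^{p^N}$ would extend to a reduced class on $X$. But all such classes are nilpotent.

Next let $1\leq j\leq n$, and suppose that $F$ is $(j-1)$-connected with $\pi=\pi_jF$ and $\pi_{j+1}F$ finite. We claim that $\pi=0$. By Lemma \ref{lem:acyclic}, $F\to K(\pi,j)$ is a $K(j)$-equivalence. By \cite{RW}, $E_j^0(F)$ is then a finite free commutative Hopf algebra of rank $|\pi|$, and it becomes \'etale after inverting $p$. If $\pi\neq0$, it follows that $E_j^0(F)[1/p]$ has a nontrivial idempotent. Since $Y$ is finite,
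\[
E_j^X[1/p]\simeq\lim_{y\in Y}E_j^{F_y}[1/p].
\]
The set of idempotents of an $\mathbb E_\infty$-ring is corepresentable, and $Y$ is simply-connected. So the idempotent extends to $E_j^0(X)[1/p]$. This ring is a nilpotent extension of a domain, which is a contradiction.

The case $j=1$ shows that $F$ is simply-connected and $K(1)$-acyclic. Then $f$ is a $K(1)$-equivalence, and by Ravenel's theorem it is a rational equivalence. So all homotopy groups of $F$ are finite, and induction on $j$ shows that $F$ is $n$-connected. By Lemma \ref{lem:acyclic} it is $K(i)$-acyclic for all $i\leq n$. This proves the first assertion.

If $X$ and $Y$ have dimension less than $2p^n$, the cofiber of $f$ has its reduced mod $p$ homology in degrees between $n+2$ and $2p^n$. The first possible differential in its Atiyah--Hirzebruch spectral sequence for $K(n)$ has length $2p^n-1$. Thus the spectral sequence collapses, and the cofiber is contractible.
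\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absolute}]
By Theorem \ref{thm:main}, $X$ is $n$-connected, rationally trivial and $K(n)$-acyclic. Let $1\leq i<n$. Theorem \ref{thm:descent} and Lemma \ref{lem:acyclic} show that $\Omega X$ is $K(i)$-acyclic. It remains to pass from $K(i)$ to $T(i)$.

Put $R=\Sigma^\infty_+\Omega X$, and let $J$ be the fiber of its augmentation. As $X$ is finite, the sphere spectrum is a compact $R$-module, and hence so is $J$. The ring spectrum $\operatorname{End}_R(J)$ therefore lies in the thick subcategory of spectra generated by $J$, so it is $K(i)$-acyclic. By the nilpotence theorem a $K(i)$-acyclic ring spectrum is $T(i)$-acyclic \cite[Lemma 2.3]{LMMT}. Its module $J\simeq\Sigma^\infty\Omega X$ is then $T(i)$-acyclic as well. So $X\to*$ is a parametric $T(i)$-equivalence of torsion spaces, and $\Phi_iX\simeq0$ by \cite[Theorem 1.2]{BHS}.
\end{proof}

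\begin{thebibliography}{EHMM}

\bibitem[AHR]{AHR} M.~Ando, M.~J.~Hopkins and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint (2010).

\bibitem[BHS]{BHS} S.~Barkan, G.~Heuts and Y.~Shi, \emph{On periodic homotopy and homology equivalences of spaces}, arXiv:2604.10867.

\bibitem[BHM]{BHM} T.~Barthel, G.~Heuts and L.~Meier, \emph{A Whitehead theorem for periodic homotopy groups}, Israel J. Math. 241 (2021); arXiv:1811.04030.

\bibitem[BR]{BR} M.~Behrens and C.~Rezk, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020).

\bibitem[BW]{BW} J.~M.~Boardman and W.~S.~Wilson, \emph{Unstable splittings related to Brown--Peterson cohomology}, Progr. Math. 196, Birkh\"auser, 2001.

\bibitem[Bou94]{Bou94} A.~K.~Bousfield, \emph{Unstable localization and periodicity}, J. Amer. Math. Soc. 7 (1994).

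\bibitem[Bou97]{Bou97} A.~K.~Bousfield, \emph{Homotopical localizations of spaces}, Amer. J. Math. 119 (1997).

\bibitem[Bou99]{Bou99} A.~K.~Bousfield, \emph{On $K(n)$-equivalences of spaces}, Contemp. Math. 239 (1999).

\bibitem[Bou01]{Bou01} A.~K.~Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[BH]{BH} L.~Brantner and G.~Heuts, \emph{The $v_n$-periodic Goodwillie tower on wedges and cofibres}, Homology Homotopy Appl. 22 (2020).

\bibitem[DG]{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques}, Masson, 1970.

\bibitem[EHMM]{EHMM} R.~Eldred, G.~Heuts, A.~Mathew and L.~Meier, \emph{Monadicity of the Bousfield--Kuhn functor}, Proc. Amer. Math. Soc. 147 (2019); arXiv:1707.05986.

\bibitem[Heu]{Heu} G.~Heuts, \emph{Lie algebra models for unstable homotopy theory}, Handbook of Homotopy Theory, CRC Press, 2020; arXiv:1907.13055.

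\bibitem[HS]{HS} M.~Hovey and H.~Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[JW]{JW} D.~C.~Johnson and W.~S.~Wilson, \emph{$BP$ operations and Morava's extraordinary $K$-theories}, Math. Z. 144 (1975).

\bibitem[Kuh04]{Kuh04} N.~J.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004).

\bibitem[Kuh08]{Kuh08} N.~J.~Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).

\bibitem[LMMT]{LMMT} M.~Land, A.~Mathew, L.~Meier and G.~Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).

\bibitem[LS]{LS} L.~Langsetmo and D.~Stanley, \emph{Nondurable $K$-theory equivalence and Bousfield localization}, $K$-Theory 24 (2001).

\bibitem[Mas]{Mas} A.~Masuoka, \emph{The fundamental correspondences in super affine groups and super formal groups}, J. Pure Appl. Algebra 202 (2005).

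\bibitem[Mil]{Mil} H.~Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984).

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Rav]{Rav} D.~C.~Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

\bibitem[RW]{RW} D.~C.~Ravenel and W.~S.~Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).

\bibitem[Tat]{Tat} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).

\end{thebibliography}

\end{document}
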